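\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\E{\mathbb E}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cK{\mathcal K}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cT{\mathcal T}
\newcommand\eps{\varepsilon}
\newcommand\dist{\operatorname{dist}}

\begin{document}
\title[Strichartz estimate and mass-critical NLS on waveguides]{Endpoint Strichartz estimate and mass-critical NLS on $\R^m\times\T^{d-m}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

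\begin{abstract}
We prove the $L^{2+4/d}$ Strichartz estimate, with no loss of derivatives, on every waveguide $\R^m\times\T^{d-m}$ with $m\ge1$. The torus may have any dimension and any shape. We deduce that the mass-critical NLS on these manifolds is globally well-posed in $L^2$, for all data in the defocusing case and below the ground state mass in the focusing case. The estimate is false without a Euclidean factor.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Statement of main results}
Let $1\le m<d$, let $\Gamma$ be any lattice of $\{0\}\times\R^{d-m}$, and put
\[
X=\R^d/\Gamma=\R^m\times\T^{d-m},\qquad p=2+\frac4d,\qquad r=\frac p2 .
\]

\begin{thm}\label{T:Str}
For all $f\in L^2(X)$,
\begin{equation}\label{E:Str}
\|e^{it\Delta}f\|_{L^p(X\times[0,1])}\lesssim_X\|f\|_{L^2(X)}.
\end{equation}
\end{thm}

Our second result concerns the mass-critical equation
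\begin{equation}\label{E:NLS}
iu_t+\Delta u=\cN(u):=\pm|u|^{4/d}u,\qquad u(0)=u_0 .
\end{equation}
Let $E_*=\infty$ for the defocusing sign $+$. For the focusing sign, let $E_*$ be the $L^2$ norm of the ground state on $\R^d$.

\begin{thm}\label{T:GWP}
If $\|u_0\|_{L^2(X)}\le E<E_*$, then \eqref{E:NLS} has a unique global solution in $C(\R;L^2(X))\cap L^p_{\rm loc}(\R;L^p(X))$. It conserves mass, depends continuously on $u_0$, and satisfies
\[
\|u\|_{L^p(X\times[-T,T])}^p\le C(X,E)(1+T).
\]
\end{thm}

\begin{remark}
The essential feature is that the torus has arbitrary dimension. A single Euclidean direction removes the loss caused by any number of periodic ones, as on $\R\times\T^2$ or $\R\times\T^{d-1}$. Estimate \eqref{E:Str} fails for $m=0$ and for every larger exponent; see Appendix \ref{S:B}. We make no claim about scattering.
\end{remark}

\subsection{Background, motivations and previous works}
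On $\T^d$, estimate \eqref{E:Str} holds with a loss of $\eps$ derivatives \cite{Bo,BD}. Takaoka and Tzvetkov \cite{TT} found that there is no loss on $\R\times\T$, and Barron, Christ and Pausader \cite{BCP} made their estimate global in time. Both proofs use that $p=4$ is an even integer. On general waveguides, Barron \cite{Ba} obtained \eqref{E:Str} with an $\eps$-loss. Whether this loss can be removed for $d\ge3$ is recorded as open in \cite{DDMYY}.

The question is hardest when the torus is large. On $\R\times\T^n$, estimate \eqref{E:Str} contains a lossless $L^{2+4/(n+1)}$ estimate on $\T^n$. This is most of the range $q<2+4/n$ conjectured by Bourgain \cite{Bo}. For $n=1$ that conjecture was proved by Deng, Fan, Guo, Guo and Luo \cite{DFGGL}; see also \cite{CDW,Par}.

For large data, the defocusing cubic equation on $\R\times\T$ is globally well-posed in $H^s$ for $s>3/5$ by \cite{DFYZZ}. Herr and Kwak \cite{HK} reached all $s>0$ on $\T^2$. Deng, Di, Fan and Zhao \cite{DDFZ} proposed to reach $L^2(\R\times\T)$ by transferring Dodson's Euclidean theorem along the lines of Ionescu and Pausader \cite{IP}. To that end they proved a version of Tao's bilinear estimate on $\R\times\T$. It holds on time intervals that shrink as the frequency grows, and they showed that this restriction is necessary in general. Theorem \ref{T:GWP} carries out their program on all waveguides.

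\subsection{More results}
Our starting point is that the time restriction in \cite{DDFZ} disappears, for exponents near $r$, when the frequencies are separated in a \emph{Euclidean} direction. Write $f_A=1_A(D_x)f$. Cubes are dyadic and half-open, and a $w$-cube has side $w$.

\begin{thm}\label{T:Bil}
There are $1<s<r$ and $c>0$ with the following property. Let $Q,Q'$ be $W$-cubes, $W\ge1$, whose projections to the $\xi_1$-axis are at distance between $W$ and $2W$. Let $\Lambda W$ be the distance between their centers. Then
\[
\|e^{it\Delta}f_Q\,e^{it\Delta}f'_{Q'}\|_{L^s(X\times[0,1])}\lesssim(\Lambda^{-1}+W^{-1})^c\,W^{d-\frac{d+2}s}\|f\|_2\|f'\|_2 .
\]
\end{thm}

The passage to Theorem \ref{T:GWP} uses a refinement of Theorem \ref{T:Str}.

\begin{thm}\label{T:Ref}
Let $\|f\|_2\le1$, let $I\subset[0,1]$ be measurable, and let $W_0\ge1$. Let $\epsilon$ be the supremum of $W^{-d/2}\|e^{it\Delta}f_Q\|_{L^\infty(X\times I)}$ over all $W$-cubes $Q$ with $W\ge W_0$. Then
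\[
\|e^{it\Delta}f\|_{L^p(X\times I)}\lesssim\big(\epsilon+W_0^{-1}+W_0^C|I|\big)^c .
\]
\end{thm}

The directions other than $x_1$ are handled by an auxiliary Euclidean estimate. Put $p_n=2+4/n$ and $p_0=\infty$. For a $w$-cube $\omega\subset\R^n$ with center $\xi_\omega$, define the parallelepiped
\[
\Pi_\omega=\big\{(\xi,\tau):\ \xi\in\omega,\ \big|\tau+|\xi|^2-|\xi-\xi_\omega|^2\big|\le nw^2\big\}.
\]
Let $\cF_w$ consist of the $h\in L^2(\R^{n+1})$ whose spectrum lies in finitely many $\Pi_\omega$. Note that $\cF_{w'}\subset\cF_w$ for $w'\le w$. Put $D^q_w(h)=(\sum_\omega\|h_\omega\|_q^2)^{1/2}$. Call a weight $0\le v\le1$ \emph{$(w,\rho)$-sparse} if, at each time, its mean on every ball of radius $1/w$ is at most $\rho$.

\begin{prop}\label{P:Dec}
Let $2<q<p_n$. There is $c>0$ such that $\|h\|_{L^q(v)}\lesssim_{n,q}\rho^cD_w^q(h)$ for all $h\in\cF_w$ and all $(w,\rho)$-sparse $v$.
\end{prop}

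For $v=1$ this is subcritical decoupling without the $\eps$-loss; compare \cite{Par} for the parabola. We need it in all dimensions and with the gain $\rho^c$. Having no published reference, we prove it in Appendix \ref{S:A}.

\subsection{Structure of the article}
Section \ref{S:2} lists the quoted results and outlines the argument. Section \ref{S:3} proves the four theorems. Appendix \ref{S:A} proves Proposition \ref{P:Dec}, and Appendix \ref{S:B} contains examples.

\subsection{Notations}
The letters $c$ and $C$ denote small and large positive constants that may change from line to line. Implicit constants may depend on $X$. The dual group of $X$ is $\widehat X\subset\R^d$.

For a symmetric convex body $B\subset\R^{n+1}$ with gauge $|\cdot|_B$, let $\phi_B$ be the probability density proportional to $(1+|z|_B)^{-100n}$. Let $\phi_w$ be the analogous density for the ball of radius $1/w$ in $\R^n$; it acts in $x$ only. For $w$-cubes $\omega$ put
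\[
T_\omega=\{|x-2t\xi_\omega|\le w^{-1},\ |t|\le w^{-2}\},\qquad S_wh=\Big(\sum_\omega\phi_w*|h_\omega|^2\Big)^{1/2}.
\]
A \emph{$w$-slab} is the union of the $w$-cubes that meet a given hyperplane. The $Cw$-neighborhood of a hyperplane lies in $O(1)$ such slabs. A function is \emph{covered} by some slabs if its spatial spectrum is.

\section{An overview}\label{S:2}
\subsection{A recall of Euclidean results}
Besides the Euclidean Strichartz estimate, we quote three theorems.
\begin{itemize}
\item (Bourgain--Demeter \cite{BD}.) If $h\in\cF_w$ has spatial spectrum in a $W$-cube of $\R^n$, then $\|h\|_{p_n}\lesssim_\delta(W/w)^\delta D^{p_n}_w(h)$ for all $\delta>0$.
\item (Tao \cite{Tao}.) Let $f,f'\in L^2(\R^d)$ have spectra in a ball of radius $N$, at distance $\gtrsim N$ from each other. Then $\|e^{it\Delta}f\,e^{it\Delta}f'\|_{L^s(\R^{d+1})}\lesssim N^{d-(d+2)/s}\|f\|_2\|f'\|_2$ for $s>\frac{d+3}{d+1}$.
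\item (Dodson \cite{D1,D2,D3}.) On $\R^d$, solutions of \eqref{E:NLS} with $\|u_0\|_2\le E<E_*$ are global, and $\|u\|_{L^p(\R^{d+1})}\le C(E)\|u_0\|_2$.
\end{itemize}
We also use three standard forms of the uncertainty principle.
\begin{itemize}
\item[(U1)] If $h$ has spectrum in a translate of a fixed dilate of the polar body of $B$, then $|h|^q\lesssim\phi_B*|h|^q$. For $F\ge0$, translation by $y$ changes $\phi_B*F$ by a factor of at most $(1+|y|_B)^{100n}$.
\item[(U2)] We have $\phi_w*|h|^2\lesssim(S_wh)^2$. Likewise $\phi_B*|h|^2\lesssim\sum_\omega\phi_B*|h_\omega|^2$ if $CB$ contains the spatial ball of radius $1/w$.
\item[(U3)] Decoupling inequalities also apply to pieces with spectra in boundedly overlapping sets $\{|\xi-\xi_i|\lesssim w,\ |\tau+|\xi|^2|\lesssim w^2\}$, by cutting them again into $Cw$-cubes. Multiplying by a band-limited bump $\psi_B$, we can therefore localize to any $B$ such that $CB$ contains the tubes $T_\omega$ involved. The right side then carries a weight $\phi_B^+$ that decays as fast as we wish. Letting $B$ grow, the inequalities pass to $\Gamma$-periodic functions.
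\end{itemize}

\subsection{Overview of our proof}
We make a Whitney decomposition, as in \cite{TVV}, in the variable $\xi_1$ alone. The pieces are slabs. A slab is a $(d-1)$-dimensional object, for which $p$ is subcritical, so Proposition \ref{P:Dec} replaces each piece by its square function over cubes at no cost.

Two waves with different velocities in $x_1$ pass each other only once. Together with decoupling, this confines their interaction to a few short time intervals, up to a power gain. On those intervals the problem is Euclidean, and Theorem \ref{T:Bil} follows. The room between $s$ and $r$ makes the Whitney sum converge and also gives Theorem \ref{T:Ref}. The latter shows that only Euclidean bubbles matter on short time intervals, and Dodson's theorem controls these.

\section{Proof of main results}\label{S:3}
\subsection{Estimates on slabs}
\begin{lemma}\label{L:slab}
Assume Proposition \ref{P:Dec} in dimension $n-1$; for $n=1$ assume nothing. Let $2<q<p_{n-1}$, and let $h\in\cF_w$, on $\R^{n+1}$, be covered by $Y$ $w$-slabs. Then, for $(w,\rho)$-sparse $v$ and $\Theta>0$,
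\begin{equation}\label{E:slab}
\|h\|_{L^q(v)}\lesssim Y\rho^cD^q_w(h),\qquad\|h1_{\{|h|>\Theta S_wh\}}\|_q\lesssim Y\Theta^{-c}D^q_w(h).
\end{equation}
\end{lemma}
\begin{proof}
We may take $Y=1$. After a rotation and a Galilean transformation, the hyperplane is $\xi_n=0$. By (U1) in the variable $x_n$, we may replace $v$ by its average in $x_n$ at scale $1/w$. The slices $x_n={\rm const}$ of this average are $(w,C\rho)$-sparse; for $n=1$ the average is $O(\rho)$. Apply Proposition \ref{P:Dec} and (U3) on each slice, and then Minkowski's inequality. This proves the first bound. By (U2), the indicator of $\{|h|>\Theta S_wh\}$ is $(w,C\Theta^{-2})$-sparse, which gives the second.
\end{proof}

\subsection{The bilinear estimate}
The next lemma is a form of refined decoupling. The iteration in its proof is that of \cite{DGL,GIOW}.

\begin{lemma}\label{L:refdec}
Let $1\le w\le W$. Let $h\in L^2(X\times\R)$ have spectrum in $\{\xi\in Q,\ |\tau+|\xi|^2|\lesssim w^2\}$, where $Q$ is a $W$-cube. Put $Gh=\sum_\theta\phi_{T_\theta}*|h_\theta|^2$, summed over $w$-cubes. Then
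\[
\int|h|^p(Gh)^{1-r}\lesssim_\delta W^\delta\int|h|^2\qquad\text{for all }\delta>0 .
\]
\end{lemma}
\begin{proof}
Let $B=\{|x-2t\xi_Q|\le1/w,\ |t|\le1/(wW)\}$, and cut $Q$ into cubes $\omega$ of side $\sim(wW)^{1/2}$. Then $T_\omega\subset CB$ and $B\subset CT_\theta$. Since $Gh=\sum Gh_\omega$, local decoupling and H\"older's inequality give
\[
\fint_{z+B}|h|^p\lesssim(W/w)^\delta\,Gh(z)^{r-1}\sum_\omega Gh_\omega(z)^{1-r}\,\phi_B^+*|h_\omega|^p(z).
\]
By (U1), $Gh$ and $Gh_\omega$ vary slowly at the scale of $B$. Dividing by $Gh(z)^{r-1}$ and integrating,
\[
\int|h|^p(Gh)^{1-r}\lesssim(W/w)^\delta\sum_\omega\int|h_\omega|^p(Gh_\omega)^{1-r}.
\]
Iterate $J$ times, with $J$ large. The final pieces satisfy $|h_\omega|^2\lesssim W^{d2^{-J}}Gh_\omega$, and Plancherel's theorem concludes.
\end{proof}

Let $u,u'$ be the two waves of Theorem \ref{T:Bil}, with unit mass.

\begin{lemma}\label{L:time}
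For each $\eps>0$ there is a union $\cT$ of $O(W^\eps)$ intervals of length $W^{-2}$ such that $\|uu'\|_{L^r(X\times([0,1]\setminus\cT))}\lesssim W^{-c(\eps)}$.
\end{lemma}
\begin{proof}
After a Galilean transformation, $|\xi_1|\lesssim W$ on $Q\cup Q'$. Let $I$ be an interval of length $w^{-2}$, where $1\le w\le W$. Let $h,h'$ be $u,u'$ multiplied by a band-limited bump adapted to $I$. Write $x=(x_1,x')$, put $\varrho(x_1,t)=\int Gh\,dx'$, and define $\varrho'$ likewise. By (U1), $Gh\lesssim w^{d-1}\varrho$, and $\varrho,\varrho'$ are essentially constant on rectangles of size $w^{-1}\times(wW)^{-1}$.

The one-dimensional bilinear $L^2$ estimate, applied to each pair of frequencies in $x'$, gives
\[
\iint\|u_\theta\|_{L^2_{x'}}^2\|u'_{\theta'}\|_{L^2_{x'}}^2\,dx_1dt\lesssim W^{-1}\|f_\theta\|_2^2\|f'_{\theta'}\|_2^2 .
\]
The same holds for translates of the two waves, so $\iint\varrho\varrho'\lesssim W^{-1}$.

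Fix $\eps'>0$ and cut $I$ into intervals of length $\sim(wW)^{-1}$. At most $O(W^{\eps'})$ of them contain a point where $\varrho\varrho'>W^{-\eps'}w^2$. On the others, $Gh\,Gh'\lesssim W^{-\eps'}w^{2d}$. By Cauchy--Schwarz, Lemma \ref{L:refdec} and $d(r-1)=2$, their union contributes to $\int|uu'|^r$ at most
\[
CW^\delta w^{-2}(W^{-\eps'}w^{2d})^{(r-1)/2}=CW^{\delta-\eps'/d}.
\]
Start with $w=1$, and repeat on each exceptional interval with $w$ replaced by $\sim(wW)^{1/2}$. Do this $J$ times, with $2^{-J}\ll\eps$ and parameters $\delta\ll\eps'_1\ll\dots\ll\eps'_J\ll\eps$. The gain at each step beats the number of intervals created before it. There remain $O(W^{\eps/2})$ intervals of length $O(W^{-2+\eps/2})$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:Bil}}]
Fix a small $\eps=\eps(d)$. Since $\|uu'\|_1\le1$, any region where $\|uu'\|_r\lesssim W^{-c}$ contributes acceptably once $s$ is close to $r$. So we only consider times in $\cT$.

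\emph{Case 1: $\Lambda\ge W^{1/4}$.} On an interval $I\ni t_0$ of length $W^{-2}$ we have
\[
|u(x,t)|^2\lesssim\big(\phi_W*|u(t_0)|^2\big)(x-2(t-t_0)\xi_Q),
\]
and similarly for $u'$. The periodization of $\phi_W$ has integral $O(W^{d-1})$ along any unit segment. Hence
\[
\int_{X\times I}|uu'|^2\lesssim W^{d-2}(\Lambda^{-1}+W^{-1}),\qquad\int_{X\times I}|uu'|\le W^{-2}.
\]
By H\"older's inequality, $\int_{X\times\cT}|uu'|^r\lesssim W^{\eps-(r-1)/4}$, which suffices.

\emph{Case 2: $\Lambda\le W^{1/4}$.} Put $N=\Lambda W$. After a Galilean transformation, all frequencies are $O(N)$. Cut $[0,1]$ into intervals $I_i$ of length $\sim W^{-3/2}\le1/N$.

The Euclidean Strichartz estimate and Tao's estimate hold on each $X\times I_i$. To see this, suppose $0\in I_i$ and let $y$ be the periodic variable. Take a Schwartz function $\psi(y)$ with small spectrum and $\sum_\gamma\psi(y+\gamma)=1$. Then $u=\sum_\gamma U(\cdot+\gamma)$, where $U=e^{it\Delta}(\psi f_Q)$ on $\R^d$. The function
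\[
\langle y\rangle^{2d}U=e^{it\Delta}\langle y+2tD_y\rangle^{2d}(\psi f_Q)
\]
is a polynomial in $Nt$. Its coefficients are free waves with the spectrum of $U$ and mass $O(1)$. So on a fundamental domain $|u|$ is dominated by a summable combination of moduli of such waves, and both estimates follow.

Let $T_if=1_{I_i\cap\cT}e^{it\Delta}f_Q$. By van der Corput's lemma in $\xi_1$, the kernel of $e^{it\Delta}1_Q(D)$ is $O(W^{d-1}|t|^{-1/2})$. For $|i-j|\ge2$, interpolation with $L^2$ and H\"older's inequality in time give
\[
\|T_iT_j^*\|_{p'\to p}\lesssim(W^{d-1/4})^{1-2/p}|\cT|^{2/p}\lesssim W^{\eps-(1-2/p)/4}.
\]
Only $O(W^\eps)$ of the $T_i$ are nonzero, so Schur's test gives $\sum_i\|T_if\|_p^2\lesssim1$. The same holds for $u'$. Thus $\sum_i\|uu'\|_{L^r(X\times(I_i\cap\cT))}\lesssim1$.

Fix $s_0\in(\frac{d+3}{d+1},r)$ and put $\frac1s=\frac\vartheta{s_0}+\frac{1-\vartheta}r$, with $\vartheta>0$ so small that $(1-\vartheta)s\ge1$. Apply H\"older's inequality and Tao's $L^{s_0}$ estimate on each $I_i$, and sum. We get $\|uu'\|_{L^s(X\times\cT)}\lesssim(\Lambda W)^{d-(d+2)/s}$. The exponent is negative, so this proves the theorem.
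\end{proof}

\subsection{The Strichartz estimates}
We prove Theorems \ref{T:Str} and \ref{T:Ref} together. Restrict to data with spectrum in a large ball. Let $\cK\ge1$ be the best constant in \eqref{E:Str} for such data; it is finite by Bernstein's inequality. Space-time norms are taken over $X\times I$.

For a dyadic interval $J$, let $u_J$ be the part of $u=e^{it\Delta}f$ with $\xi_1\in J$. Write $J\sim J'$ if $|J|=|J'|\ge1$, the intervals do not touch, and their parents do. Since $p<p_{d-1}$, Lemma \ref{L:slab} applies to $u_J$ at scale $W=|J|$, by (U3) and a band-limited time cutoff. Using it at a slightly larger exponent with Bernstein's inequality, and interpolating with $L^2$, we get
\begin{equation}\label{E:smallW}
\|u_J\|_p\lesssim W^C|I|^c\|f_J\|_2 .
\end{equation}

We will twice use the following case of H\"older's inequality, valid because $1<r\le2$. If $h,h'$ are independent random functions with $\|h\|_p,\|h'\|_p\le Y$, then
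\begin{equation}\label{E:Holder}
\big\|(\E|h|^2\,\E|h'|^2)^{1/2}\big\|_r\le Y^{2(2-r)}\big(\E\|hh'\|_r^r\big)^{(r-1)/r}.
\end{equation}

\emph{Step 1: one pair of slabs.} Let $J\sim J'$ have length $W$. Choose a $W$-cube $Q$ over $J$ with probability $\|f_Q\|_2^2/\|f_J\|_2^2$. Let $h$ be $u_Q/\|f_Q\|_2$, translated by a random vector of law $\phi_W$. Then $\E|h|^2=(S_Wu_J)^2/\|f_J\|_2^2$. Define $Q',h'$ independently from $J'$, and put $\epsilon_Q=W^{-d/2}\|u_Q\|_\infty/\|f_Q\|_2\lesssim1$. Theorem \ref{T:Bil} and H\"older's inequality give
\[
\|hh'\|_r\lesssim\big(\epsilon_Q\epsilon_{Q'}(\Lambda^{-1}+W^{-1})\big)^c .
\]
By \eqref{E:slab},
\[
\|u_Ju_{J'}\|_r\lesssim\Theta^2\|S_Wu_J\,S_Wu_{J'}\|_r+\Theta^{-c}\cK^2\|f_J\|_2\|f_{J'}\|_2 .
\]
Apply \eqref{E:Holder} and optimize in $\Theta$. This yields
\begin{equation}\label{E:pair}
\|u_Ju_{J'}\|_r\lesssim\cK^{2-c}\|f_J\|_2\|f_{J'}\|_2\Big(\E\big[\epsilon_Q\epsilon_{Q'}(\Lambda^{-1}+W^{-1})\big]\Big)^c .
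\end{equation}

Let $g(\xi_1)=\|\widehat f(\xi_1,\cdot)\|_2$. By Cauchy--Schwarz and Minkowski, $\E\epsilon_Q\lesssim W^{-1/2}\|g\|_{L^1(J)}/\|g\|_{L^2(J)}$. Split $f_J$ and $f_{J'}$ according to the dyadic size of $g$, and apply \eqref{E:pair} to each pair of pieces. The sum is a product of Lorentz $L^{b_0,1}$ norms of $g$, with $b_0<2$. Hence, for $b_0<b<2$,
\begin{equation}\label{E:pair2}
\|u_Ju_{J'}\|_r\lesssim\cK^{2-c}a_Ja_{J'},\qquad a_J:=|J|^{\frac12-\frac1b}\|g\|_{L^b(J)} .
\end{equation}
Two intervals $J,K$ of length $W$ at distance $lW$, $l\ge1$, lie in a pair $\tilde J\sim\tilde K$ of length $\sim lW$. Applying \eqref{E:pair2} to that pair and to $f_J+f_K$ gives
\begin{equation}\label{E:far}
\|u_Ju_K\|_r\lesssim\cK^{2-c}\,l^{1-2/b}a_Ja_K .
\end{equation}

\emph{Step 2: one scale.} Take $n$ pairs $J\sim J'$ of length $W$ with $a_J^2+a_{J'}^2\sim a^2$. Let $h,h'$ be independent copies of $|u_Ju_{J'}|^{1/2}$ for a uniformly chosen pair. By \eqref{E:Holder}, \eqref{E:pair2} and \eqref{E:far},
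\[
\Big\|\sum|u_Ju_{J'}|\Big\|_r\lesssim\cK^{2-c}a^2n^{1-c}.
\]
Summing over dyadic $a$, we find $\beta>1$ such that, for any set of pairs of length $W$,
\begin{equation}\label{E:scale}
\Big\|\sum|u_Ju_{J'}|\Big\|_r\lesssim\cK^{2-c}\big\|a_J^2+a_{J'}^2\big\|_{\ell^\beta}.
\end{equation}

\emph{Step 3: all scales.} Let $\|f\|_2\le1$. Write $|u|^2=F_0+\sum_{W\ge1}F_W$, where $F_W=\sum u_J\overline{u_{J'}}$ over the pairs $J\sim J'$ of length $W$. The near-diagonal term satisfies $|F_0|\lesssim\sum_{|J|=1}|u_J|^2$, so $\|F_0\|_r\lesssim|I|^c$ by \eqref{E:smallW}.

As in \cite{KT}, write $g=\sum g_k$ with $|\operatorname{supp}g_k|\le2^k$, $|g_k|\le\alpha_k2^{-k/2}$ and $\sum\alpha_k^2\lesssim1$. For $g_k$ in place of $g$, the sequence $(a_J)_{|J|=W}$ has $\ell^2$ norm at most $\alpha_k$ and $\ell^\infty$ norm at most $\alpha_k2^{-c|k-\log_2W|}$. So \eqref{E:scale} and Young's inequality give $\sum_W\|F_W\|_r\lesssim\cK^{2-c}$. With $I=[0,1]$ we obtain $\cK^2\lesssim\cK^{2-c}$. This proves Theorem \ref{T:Str}.

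\emph{Step 4: the refinement.} Let $\delta=\sup_{J\sim J'}\|u_Ju_{J'}\|_r$. At each scale, $O(\delta^{-1/2})$ pairs have $a_J^2+a_{J'}^2\ge\delta^{1/2}$. Using \eqref{E:scale} for the others, we get $\|F_W\|_r\lesssim\delta^c$. Since $F_W$ has frequency $\sim W$ in $x_1$, Littlewood--Paley theory gives
\[
\Big\|\sum F_W\Big\|_r^r\lesssim\sum\|F_W\|_r^r\lesssim\delta^{c(r-1)}.
\]
It remains to bound $\delta$. For $W<W_0$ use \eqref{E:smallW}. For $W\ge W_0$ we have $\epsilon_Q\|f_Q\|_2\le\epsilon$. Separating $\Lambda\le\Lambda_0$ from $\Lambda>\Lambda_0$,
\[
\sum_{Q,Q'}\|f_Q\|_2^2\|f_{Q'}\|_2^2\,\epsilon_Q\epsilon_{Q'}(\Lambda^{-1}+W^{-1})\lesssim\epsilon^2\Lambda_0^d+\Lambda_0^{-1}+W_0^{-1}.
\]
Optimize in $\Lambda_0$ and use \eqref{E:pair}. This proves Theorem \ref{T:Ref}. \qed

\subsection{Global well-posedness}
We follow the scheme of \cite{IP}, with profiles of the type in \cite{BV}. By Theorem \ref{T:Str} and the Christ--Kiselev lemma, on intervals of length at most one,
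\[
\|u\|_{L^\infty L^2\cap L^p}\lesssim\|u(0)\|_2+\|(i\partial_t+\Delta)u\|_{p'} .
\]
Also $\|\cN(u)-\cN(v)\|_{p'}\lesssim(\|u\|_p+\|v\|_p)^{4/d}\|u-v\|_p$. As on $\R^d$, these two bounds give local well-posedness, mass conservation and stability (cf.\ \cite{TVZ}). Stability means the following. If $\|\tilde u\|_p\le A$ and $\|(i\partial_t+\Delta)\tilde u-\cN(\tilde u)\|_{p'}\le\eps(A)$, then the solution with datum $\tilde u(0)$ exists on the same interval and has $L^p$ norm at most $A+1$.

Let $\|f_k\|_2\le E<E_*$ and $I_k=[0,T_k]$ with $T_k\to0$. We claim that, along a subsequence, the solutions with data $f_k$ exist on $I_k$ and are bounded in $L^p$. By contradiction, the claim gives an existence time and a bound that depend only on $X$ and $E$. Theorem \ref{T:GWP} then follows from mass conservation and time reversal.

\emph{Frames.} A frame is a sequence $(N_k,\xi_k,x_k,t_k)$ with $N_k\to\infty$, $\xi_k\in\widehat X$, $x_k\in X$ and $t_k\in I_k$. Let $[x]$ be the representative of $x$ in a fixed convex fundamental domain centered at $0$. Put
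\[
\cG_kU(x,t)=e^{i(x\cdot\xi_k-t|\xi_k|^2)}N_k^{d/2}\,U\big(N_k[x-x_k-2(t-t_k)\xi_k],\,N_k^2(t-t_k)\big).
\]
Then $\cG_k$ is a contraction on $L^p$, $N_k^2\cG_k$ is a contraction on $L^{p'}$, and $\cN(\cG_kU)=N_k^2\cG_k\cN(U)$. Let $G_k\varphi$ be the datum of the free wave that equals $\cG_k(e^{is\Delta}\varphi)$ at time $t_k$. Then $G_k$ is a contraction from $L^2(\R^d)$ to $L^2(X)$, and $\|G_k\varphi\|_2\to\|\varphi\|_2$.

Summing over all representatives gives instead an operator $\cG_k^\Gamma$, which intertwines the Schr\"odinger operators. For Schwartz functions on bounded time intervals, it differs from $\cG_k$ by $O(N_k^{-\infty})$. If $\widehat\varphi\in C_c^\infty$, then van der Corput's lemma in $\xi_1$ and $d\ge2$ give, for all $W$-cubes $Q$ with $W\ge1$,
\begin{equation}\label{E:ext}
W^{-d/2}\big\|(\cG_k^\Gamma e^{is\Delta}\varphi)_Q(t)\big\|_\infty\lesssim_\varphi\big(N_k^2|t-t_k|\big)^{-1/2}.
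\end{equation}

Call two frames orthogonal if
\[
|\log(N_k/N_k')|+|\xi_k-\xi_k'|/N_k+N_k^2|t_k-t_k'|+N_k\dist\big(x_k',x_k+2(t_k'-t_k)\xi_k\big)\to\infty .
\]
In that case
\begin{equation}\label{E:orth}
\langle G_k\varphi,G_k'\varphi'\rangle\to0,\qquad\|\cG_kU\,\cG_k'U'\|_r\to0\qquad(\varphi,\varphi'\in L^2,\ U,U'\in L^p).
\end{equation}
To check this, consider along subsequences the first of the four terms that diverges. For $\widehat\varphi,\widehat\varphi'\in C_c^\infty$, the first limit follows respectively from Cauchy--Schwarz, disjoint spectra, \eqref{E:ext} and spatial decay. For $U,U'\in C_c$, the second follows by comparing supports. When $|\xi_k-\xi_k'|\gg N_k\sim N_k'$, the supports meet for a fraction $O(N_k/|\xi_k-\xi'_k|+1/N_k)$ of their lifetime. If the frames are not orthogonal, then along a subsequence $G_k'\varphi-G_kV\varphi\to0$ for some unitary $V$ and all $\varphi$.

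\emph{Profile decomposition.} Suppose $\|e^{it\Delta}f_k\|_{L^p(X\times I_k)}\ge\delta$. Apply Theorem \ref{T:Ref} with $W_0\to\infty$ slowly. It gives $N_k$-cubes $Q_k$, with $N_k\to\infty$, and points where $|e^{it_k\Delta}(f_k)_{Q_k}(x_k)|\gtrsim\delta^CN_k^{d/2}$. Take $\xi_k\in\widehat X$ within $O(1)$ of the corner of $Q_k$. Up to a phase and $o(1)$, the left side equals $cN_k^{d/2}\langle f_k,G_k\varphi\rangle$ with $\widehat\varphi=1_{[0,1)^d}$. So a subsequence of $G_k^*f_k$ has a weak limit of norm $\gtrsim\delta^C$.

Subtract this profile and repeat. After a diagonal argument,
\[
f_k=\sum_{j\le J}G_k^j\varphi^j+R_k^J,\qquad\sum_j\|\varphi^j\|_2^2\le E^2,\qquad\lim_{J}\limsup_k\|e^{it\Delta}R^J_k\|_{L^p(X\times I_k)}=0 .
\]
The frames are pairwise orthogonal. Indeed, by induction and \eqref{E:orth}, $(G^j_k)^*R^J_k\rightharpoonup0$ for $j\le J$. The next frame has a nonzero weak limit, so it is orthogonal to the first $J$.

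\emph{Nonlinear profiles.} Fix a frame. We may assume $-N_k^2t_k\to s_\infty\in[-\infty,0]$. Given $(\varphi,H)\in L^2\times L^{p'}$, define $U$ on $\R^{d+1}$ and $v_k$ on $X\times I_k$ by
\[
U=e^{is\Delta}\varphi-i\int_{s_\infty}^se^{i(s-s')\Delta}H\,ds',\qquad(i\partial_t+\Delta)v_k=N_k^2\cG_kH,\quad v_k(0)=G_k\varphi .
\]
Then
\begin{equation}\label{E:approx}
\|v_k-\cG_kU\|_{L^p(X\times I_k)}\to0 .
\end{equation}
Indeed, both terms are uniformly bounded linear functions of $(\varphi,H)$. So we may assume that the spatial Fourier transforms of $\varphi$ and $H$ are smooth and compactly supported in all variables. Then $v_k=\cG_k^\Gamma U+o(1)$, which settles the times $N_k^2|t-t_k|\le S$. For $\pm s\ge S$, with $S$ large, $U$ is a free wave. By \eqref{E:ext} and Theorem \ref{T:Ref}, the norm of $\cG_k^\Gamma U$ there is $O(S^{-c})+o(1)$. The norm of $\cG_kU$ there is small too.

For each $j$, let $U^j$ solve the above integral equation with $\varphi=\varphi^j$ and $H=\cN(U^j)$. It exists near $s_\infty$ by contraction and has mass $\|\varphi^j\|_2^2$. By Dodson's theorem it is global, with $\|U^j\|_p\le C(E)\|\varphi^j\|_2$. Put $\tilde u_k=\sum_{j\le J}v_k^j+e^{it\Delta}R_k^J$. Then
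\[
\tilde u_k(0)=f_k,\qquad(i\partial_t+\Delta)\tilde u_k=\sum_{j\le J}\cN(\cG_k^jU^j).
\]
By \eqref{E:orth} and \eqref{E:approx}, $\limsup_k\|\tilde u_k\|_p\le A(E)$ independently of $J$. For the same reason,
\[
\|(i\partial_t+\Delta)\tilde u_k-\cN(\tilde u_k)\|_{p'}\lesssim_E\|e^{it\Delta}R_k^J\|_p+o(1).
\]
Take $J$ large, then $k$ large, and apply stability. This proves the claim and Theorem \ref{T:GWP}. \qed

\appendix
\section{Epsilon-removal for subcritical decoupling}\label{S:A}
We prove Proposition \ref{P:Dec} by induction on $n$, so Lemma \ref{L:slab} is available in $\R^n$. We first reduce to a multilinear estimate, in the spirit of Bourgain--Guth \cite{BG} but without loss. This settles exponents near $2$. A continuity argument then raises the exponent. Scales are chosen according to the distribution of mass rather than by length, an idea used for curves by Cushman, Demeter and Wu \cite{CDW}.

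\subsection{Setup}
In this appendix $p\in(2,p_{n-1})$ is a free exponent and $r=p/2$. Exponents denoted $c,C$ can be taken locally uniform in $p$, by interpolation. The Fourier projections to the $\Pi_\omega$ are uniformly bounded on $L^p$. So decoupling inequalities for a fixed family of cubes and a fixed weight can be interpolated.

By symmetry, consider $f\in\cF_1$ with spatial spectrum in $[0,R)^n$, $R$ dyadic. Let $\cD\ge1$ be the best constant in $\|f\|_p\le\cD D^p_1(f)$ for such $f$. For a union $A$ of unit cubes $\theta$, put $\nu(A)=\cD^2\sum_{\theta\subset A}\|f_\theta\|_p^2$. Then
\[
\|f_A\|_p^2\le\nu(A).
\]
Call $f$ \emph{admissible} if $\nu$ has total mass at most $1$. The function $\nu(A)^{-1/2}f_A$ is admissible, and translating the pieces $f_\theta$ separately does not change $\nu$.

Fix $0<\rho\le1$. The letter $v$ denotes a $(1,\rho)$-sparse weight; this class is closed under convolution with probability measures. Put $\lambda=\rho^c/\cD$ with $c$ small. For admissible $f$ we have $\|S_1f\|_{L^p(v)}\lesssim\lambda$. If $f$ is covered by $Y$ unit slabs, then also $\|f\|_{L^p(v)}\lesssim Y\lambda$. If it is covered by $Y$ $w$-slabs, then \eqref{E:slab} gives, for $0<\delta<1$,
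\begin{equation}\label{E:star}
|f|\le(Y/\delta)^CS_wf+e,\qquad\|e\|_p\lesssim\delta .
\end{equation}
We also record the Paley--Zygmund inequality. For a random variable $h$, an event $\mathcal E$, $F>0$ and $\delta\le\frac12$,
\begin{equation}\label{E:PZ}
\E|h|^p\le F^p,\quad\E1_{\mathcal E}|h|^2\ge\delta^2F^2\quad\Longrightarrow\quad\mathbb P\big(\mathcal E,\ |h|\ge\delta F/2\big)\ge\delta^C .
\end{equation}

\subsection{Choice of a scale}
The first lemma is a velocity averaging estimate \cite{GLPS}. Compare the high--low method of \cite{GMW} and the cone orthogonality in \cite{CDW}.

\begin{lemma}\label{L:avg}
If $f$ is admissible and every $w$-slab has $\nu$-mass at most $\delta$, then $\|S_wf\|_{L^p(v)}\lesssim\delta^c+\lambda$.
\end{lemma}
\begin{proof}
Write $|f_\omega|^2=\psi*|f_\omega|^2+g_\omega$, where $\psi(x)$ is Schwartz and $\widehat\psi=1$ on the unit ball. By (U2), the first terms contribute $O(S_1f)$ to $S_wf$.

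The spectrum of $g_\omega$ lies in the cone $|\tau+2\xi_\omega\cdot\xi|\le Cw|\xi|$. Let $m_\omega=\chi\big((\tau+2\xi_\omega\cdot\xi)/(w|\xi|)\big)$, with $\chi\in C_c^\infty$ chosen so that $m_\omega=1$ on this cone. After a linear change of variables, $m_\omega$ is a fixed Mikhlin multiplier. At each frequency, the cubes with $m_\omega\ne0$ lie in $O(1)$ slabs. Hence
\[
(h_\omega)\mapsto\sum\nu(\omega)m_\omega(D)h_\omega
\]
maps $L^s(\nu\times dz)$ to $L^s$ with norm $O(1)$ for $1<s<\infty$, and with norm $O(\delta^{1/2})$ for $s=2$. Interpolate, and take $s=r$ and $h_\omega=g_\omega/\nu(\omega)$. This gives $\|\sum g_\omega\|_r\lesssim\delta^c$.
\end{proof}

Let $C_1$ be a large exponent, fixed in the next proof. Call $f_A$ \emph{$M$-regular at scale $w$} if $A$ is covered by $M^{C_1}$ $w$-slabs and meets every $w$-slab in mass at most $1/M$.

\begin{lemma}\label{L:reg}
Let $\eta$ be small and $M\ge1/\eta$. An admissible $f$ is the sum of at most $1/\eta$ $M$-regular pieces $f_A$ and a remainder with $L^p(v)$ norm $O(\eta^c+M^C\lambda^{1/p})$.
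\end{lemma}
\begin{proof}
Remove regular pieces of mass at least $\eta$ as long as possible, and let $A^*$ be what is left. Fix a dyadic $1\le w<R$. Successively remove from $A^*$ the $w$-slabs whose remaining mass exceeds $1/M$, and call the removed set $A_w$. Continue with the threshold $M^{-C_1}$, removing $A'_w$ and leaving $A_w''$. Then $A_w$ is covered by $M$ slabs. The set $A'_w$ is regular, so $\nu(A'_w)<\eta$. Put $A_R=A^*$. For $w'\le2w$,
\[
\nu(A_{w'}\setminus A_w)\le\eta+CM^{1-C_1}\le2\eta .
\]
Let $w_0=R$. Let $w_i$ be the largest scale below $w_{i-1}$ with $\nu(A_{w_i})\le\nu(A_{w_{i-1}})-\eta^{1/2}$, or $1$ if there is none. We reach $1$ after $O(\eta^{-1/2})$ steps. By the last display, the sets
\[
P_i=A_{w_0}\cap\dots\cap A_{w_{i-1}}\cap A''_{w_i}
\]
have mass $O(\eta^{1/2})$. The rest of $A^*$ consists of a subset of $A_1$ and a set of mass $O(\eta^{1/2})$. These contribute $O(M\lambda+\eta^{1/4})$.

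Writing $f_i=f_{P_i}$, we have
\[
\Big|\sum f_i\Big|\le\max_i|f_i|+\sum_{i<j}\min(|f_i|,|f_j|).
\]
The first term has norm at most $(\sum\nu(P_i)^r)^{1/p}\lesssim\eta^c$. Let $i<j$ and $w=w_i$. Then $P_j$ is covered by $M$ $w$-slabs, while $P_i$ meets each $w$-slab in mass at most $M^{-C_1}$. Apply \eqref{E:star} to $f_j$, then Cauchy--Schwarz on balls of radius $1/w$, and then Lemma \ref{L:avg}:
\begin{align*}
\int\min(|f_i|,|f_j|)^pv&\lesssim M^{-2p}+M^C\int|f_i|(S_wf_j)^{p-1}v\\
&\lesssim M^{-2p}+M^C\|S_wf_i\|_{L^p(\phi_w*v)}\lesssim M^{-2p}+M^C(M^{-cC_1}+\lambda).
\end{align*}
Here $c,C$ do not depend on $C_1$. Take $C_1$ large and sum over the $O(M)$ pairs.
\end{proof}

\subsection{Multilinear estimates}
We adapt the heat flow method of Bennett, Carbery and Tao \cite{BCT}. Kakeya-type inequalities for vector fields also appear in \cite{DP}.

\begin{lemma}\label{L:heat}
Let $k\ge1$ and $0<\theta<1/k$. There is $\eps_0>0$ with the following property. Let $V_j=\rho_j(e_j+a_j)$, $0\le j\le k$, be bounded divergence-free fields on $\R^{k+1}$ with $\rho_j\ge0$, $a_j\perp e_j$ and $|a_j|\le\eps_0$. Then $e^{s\Delta}\prod\rho_j^\theta\lesssim\prod(e^{s\Delta}\rho_j)^\theta$ for all $s>0$.
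\end{lemma}
\begin{proof}
By approximation, the fields are smooth with bounded derivatives and $\inf\rho_j>0$. Let them evolve by the heat equation, which preserves the hypotheses. Put $u_j=\rho_j(1-|a_j|^2/\eps_0)\sim\rho_j$. Since $\rho_j$ and $\rho_ja_j$ are caloric,
\[
(\partial_s-\Delta)u_j=2\eps_0^{-1}\rho_j|\nabla a_j|^2 .
\]
With $b_j=\nabla\log u_j$ and $U=\prod u_j^\theta$, it follows that
\[
\frac{(\partial_s-\Delta)U}{\theta U}\ge\sum|b_j|^2+\frac2{\eps_0}\sum|\nabla a_j|^2-\theta\Big|\sum b_j\Big|^2 .
\]
The divergence condition gives $|b_j\cdot e_j|\le\eps_0|b_j|+C|\nabla a_j|$. The $l$-th coordinate of $\sum b_j$ has $k$ terms besides $b_l\cdot e_l$. Therefore
\[
\Big|\sum b_j\Big|\le(\sqrt k+\eps_0)\Big(\sum|b_j|^2\Big)^{1/2}+C\Big(\sum|\nabla a_j|^2\Big)^{1/2}.
\]
As $\theta k<1$, $U$ is a supersolution for small $\eps_0$. Hence $e^{s\Delta}U(0)\le U(s)$.
\end{proof}

Fix $\theta_k\in(\frac1{k+1},\frac1k)$ for $1\le k\le n$, put $\theta_0=2$, and then fix a large constant $L$. Call $W$-cubes $\Omega_0,\dots,\Omega_k$ with centers $\xi_j$ \emph{transversal} if
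\[
\Big|\sum a_j\xi_j\Big|\ge L^{n+1-k}W|a|\qquad\text{whenever }\sum a_j=0 .
\]
Let $H$ be the $k$-flat through points $\eta_j$ with $|\eta_j-\xi_j|\le C_nW$, where $C_n$ depends only on $n$. For $w\le W$ define the plank
\[
B(H,w)=\Big\{\sum s_j(2\eta_j,1)+(y,0):\ |s_j|\le w^{-2},\ y\perp H,\ |y|\le w^{-1}\Big\}.
\]
A fixed dilate of it contains $T_\omega$ for all $w$-cubes $\omega\subset\bigcup\Omega_j$ within $O(w)$ of $H$. For $k=n$, a fixed dilate also contains the spatial ball of radius $W/w^2$.

\begin{lemma}\label{L:MR}
Let $h_j\in L^2$ have spectrum in $\{|\xi-\xi_j|\le C_nW,\ \dist(\xi,H)\lesssim w,\ |\tau+|\xi|^2|\lesssim w^2\}$. Then, with $B=B(H,w)$,
\[
\fint_B\prod_j|h_j|^{2\theta_k}\lesssim\prod_j\big(\|h_j\|_2^2/|B|\big)^{\theta_k}.
\]
\end{lemma}
\begin{proof}
For $k=0$ this is Bernstein's inequality. Otherwise move $H$ to $\R^k\times\{0\}$, freeze the remaining variables and use Bernstein's inequality in them. This reduces matters to $k=n$. Write $h_j=\int_{|\sigma|\lesssim w^2}e^{i\sigma t}u_\sigma\,d\sigma$ with free waves $u_\sigma$. Then $|h_j|^2\lesssim w^2\int|u_\sigma|^2d\sigma$ and $\int\|u_\sigma(0)\|_2^2d\sigma\sim\|h_j\|_2^2$.

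For each such wave $u$, let $Z=(D_x-\eta_j)/(4C_nW)$. Summing over all words $\alpha$ in the components of $Z$, put
\[
\varrho=\sum_\alpha|Z^\alpha u|^2,\qquad J=2\sum_\alpha\operatorname{Re}\big(\overline{Z^\alpha u}\,D_xZ^\alpha u\big).
\]
Then $\varrho\ge|u|^2$, $\int\varrho\,dx\le2\|u(0)\|_2^2$, and $(J,\varrho)$ is divergence-free in space-time. By Cauchy--Schwarz, $|J-2\eta_j\varrho|\le8C_nW\varrho$. By transversality, in the basis $e_l=(2\eta_l,1)$ this field lies in a cone of aperture $O(1/L)$ about $e_j$. Integrate these fields against $w^2d\sigma$ and apply Lemma \ref{L:heat} with $s=w^{-4}$. The heat kernel is $\gtrsim|B|^{-1}$ on $B$ and $\lesssim|B|^{-1}e^{-cw^4t^2}$ everywhere, which gives the claim.
\end{proof}

For admissible $f_j$ with spectra in transversal $W$-cubes $\Omega_0,\dots,\Omega_n$, and $1\le w\le W$, put
\[
\cA(w)=\sup\Big\|\prod_j\Big(\sum_{\omega\subset\Omega_j}\mu_\omega*|f_{j,\omega}|^2\Big)^{\frac1{n+1}}\Big\|_r\le1 .
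\]
The supremum is over probability measures $\mu_\omega$ indexed by the $w$-cubes. Each sum is an average over separate translations of the pieces. So Lemma \ref{L:avg} gives
\begin{equation}\label{E:Asmall}
\cA(w)\lesssim(\delta+\cD^{-1})^c\quad\text{if, for some $j$, every $w$-slab has $\nu_j$-mass at most $\delta$.}
\end{equation}
Next is the ball inflation of Bourgain and Demeter \cite{BD2}, without loss.

\begin{lemma}\label{L:infl}
Suppose $r_0:=(n+1)\theta_n\le r$, and let $\kappa=\frac{r_0-1}{r-1}$. Then $\cA(w)\lesssim\cA(w')^\kappa$ whenever $\max(1,w^2/W)\le w'\le w$.
\end{lemma}
\begin{proof}
By (U1), $\mu_\omega*|f_{j,\omega}|^2\lesssim g_\omega:=\phi_{T_\omega}*\mu_\omega*|f_{j,\omega}|^2$. Let $B$ be a translate of $B(\R^n,w)$. On $B$, $g_\omega$ is comparable to a function $\gamma_\omega$ that is constant in the direction $(2\xi_\omega,1)$ and vanishes on the lines missing $B$. Put $s=r/r_0$ and $a_\omega=(\fint_{CB}g_\omega^s)^{1/s}$. Then
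\[
\Big(\sum\gamma_\omega\Big)^s\le\Big(\sum a_\omega\Big)^{s-1}\sum a_\omega^{1-s}\gamma_\omega^s .
\]
Lemma \ref{L:heat}, applied to the fields $\sum_{\omega\subset\Omega_j}a_\omega^{1-s}\gamma_\omega^s\,(2\xi_\omega,1)$, gives
\[
\fint_B\prod_j\Big(\sum_{\omega\subset\Omega_j}g_\omega\Big)^{\frac r{n+1}}\lesssim\prod_j\Big(\sum_{\omega\subset\Omega_j}a_\omega\Big)^{\frac r{n+1}}.
\]
Since $\frac1s=\kappa+\frac{1-\kappa}r$,
\[
\sum a_\omega\le\Big(\sum\fint_{CB}g_\omega\Big)^\kappa\Big(\sum\Big(\fint_{CB}g_\omega^r\Big)^{1/r}\Big)^{1-\kappa}.
\]
By (U2), the first sum is dominated by a sum of the type in $\cA(w')$. The second has $L^r$ norm at most $1$ as a function of the center of $B$. Integrate over the center and use H\"older's inequality.
\end{proof}

\subsection{From linear to multilinear}
Let $\cM_k\le1$ be the supremum of $\|\min_{j}|f_j|\|_{L^p(v)}$ over all $v$ and all admissible $f_0,\dots,f_k$ with spectra in transversal cubes of side at least $1$.

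\begin{prop}\label{P:red}
$\cM_0\lesssim(\cM_n+\lambda)^c$.
\end{prop}
\begin{proof}
It suffices to prove $\cM_k\lesssim M^{-c}+M^C(\cM_{k+1}+\lambda^{1/p})$ for $k<n$ and all large $M$, and then to optimize in $M$. Apply Lemma \ref{L:reg} with $\eta$ a small power of $1/M$. This reduces us to showing
\begin{equation}\label{E:goal}
\big\|\min_j|f_j|\big\|_{L^p(v)}\lesssim M^{-c}+M^C\cM_{k+1}
\end{equation}
for $M$-regular $f_j$ with spectra in transversal $W$-cubes $\Omega_j$.

Let $w$ be the largest of their scales, say that of $f_0$. If $w\ge W$, then $f_0$ has mass at most $1/M$ and we are done. Otherwise every $f_j$ is covered by $M^{C_1}$ $w$-slabs, and $\nu_0$ gives each $w$-slab mass at most $1/M$. For $w$-cubes $\omega\subset\Omega_j$ we drop the index $j$ and write
\[
\tilde f_\omega=\nu(\omega)^{-1/2}f_{\omega},\qquad F_0^p=\sum_\omega\nu(\omega)|\tilde f_\omega|^p,\qquad\|F_0\|_p\lesssim1 .
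\]

\emph{Step 1: flats.} Let $\vec\omega=(\omega_0,\dots,\omega_k)$ with $\omega_j\subset\Omega_j$. Let $N(\vec\omega)$ be the set of $w$-cubes in $\bigcup\Omega_j$ whose centers are within $L^{n+1-k}w$ of the flat through the centers of the $\omega_j$. If $\omega\subset\bigcup\Omega_j$ is not in $N(\vec\omega)$, then $(\vec\omega,\omega)$ is transversal.

Consider the net of flats $H$ through points $\xi_j+y_j$. Here the $y_j$ have size $O(W)$ and range over a lattice of spacing $w$ orthogonal to the flat through the $\xi_j$. Let $N(H)$ be the set of cubes within $Cw$ of $H$. By transversality, an affine function on the flat through the $\xi_j$ is determined at the $\xi_j$, up to $O(w)$, by its values up to $O(w)$ at one point $O(W)$-close to each $\xi_j$. Viewing our flats as graphs of such functions, we get:
\begin{itemize}
\item[(a)] each $N(\vec\omega)$ lies in some $N(H)$;
\item[(b)] given $\vec\omega$, only $O(1)$ of the sets $N(H)$ meet $N(\vec\omega)$ inside every $\Omega_j$.
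\end{itemize}
By (b), $\sum_H\prod_j\nu_j(N(H))\lesssim1$. Since $k<n$, each $N(H)$ lies in $O(1)$ slabs. Let $f_{j,H}$ be the part of $f_j$ on $N(H)$, and put $P_H=\min_j|f_{j,H}|$.

\emph{Step 2: narrow points.} For a probability measure $\mu$ and a set $\mathcal S$ of cubes, put
\[
F_\mu^p=\mu*F_0^p,\qquad G_j(\mathcal S)^2=\sum_{\omega\in\mathcal S,\ \omega\subset\Omega_j}\mu*|f_\omega|^2 .
\]
Choose $\omega_j\subset\Omega_j$ with probability $\nu(\omega_j)$. Let $h_j$ be $\tilde f_{\omega_j}$ translated by a vector of law $\mu$, and let $h_j=0$ with the remaining probability. Make these choices independently, and let $(\omega'_j,h'_j)$ be independent copies. Define
\[
\cB_\mu^p=\sum_l\E\Big[1_{\{\omega_l'\notin N(\vec\omega)\}}\min(|h_0|,\dots,|h_k|,|h'_l|)^p\Big].
\]
Then $\|\cB_\mu\|_{L^p(v)}\lesssim\cM_{k+1}$ for every $v$.

Suppose that at some point $F\ge F_\mu$ and $G_j(\text{all cubes})\ge\delta F$ for all $j$. Then
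\begin{equation}\label{E:alt}
\cB_\mu\ge\delta^CF,\qquad\text{or some $\vec\omega$ has }G_j(N(\vec\omega)^c)<\delta F\text{ for all }j .
\end{equation}
Indeed, if the second option fails, apply \eqref{E:PZ} to each $h_j$ and then, given $\vec\omega$, to a suitable $h'_l$.

\emph{Step 3: reduction to few flats.} Take $\mu=\phi_w$. By \eqref{E:star}, there is $F\ge F_\mu+|f_0|$ with $\|F\|_p\lesssim1$ and
\[
|f_j|\le M^{C'}S_wf_j+F/M .
\]
Put $\delta_1=M^{-C'-1}$. Call $H$ \emph{heavy} if $\nu_j(N(H))\ge\delta_1^C$ for all $j$, with $C$ as in \eqref{E:PZ}. There are $O(M^C)$ heavy flats. So, after enlarging $F$ while keeping $\|F\|_p\lesssim1$, \eqref{E:star} also gives
\[
|f_j-f_{j,H}|\le M^{C''}S_w(f_j-f_{j,H})+F/M\qquad\text{for all heavy }H .
\]
At a point where $\min|f_j|>4F/M$ we have $S_wf_j\ge3\delta_1F$. Apply \eqref{E:alt} with $\delta=\min(\delta_1,M^{-C''-1})$. In the second case, (a) gives $H$ with $G_j(N(H))\ge\delta_1F$ and $G_j(N(H)^c)<\delta F$ for all $j$. This $H$ is heavy by \eqref{E:PZ}, and $|f_j-f_{j,H}|\le|f_j|/2$. Thus, everywhere,
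\begin{equation}\label{E:point}
\min_j|f_j|\le4F/M+M^C\cB_{\mu}+2\max_{H\text{ heavy}}P_H .
\end{equation}

\emph{Step 4: one plank.} Fix a heavy $H$, and put $B=B(H,w)$,
\[
F_H^p=\phi_B*F_0^p,\qquad m_H^2=\min_j\sum_{\omega\in N(H),\ \omega\subset\Omega_j}\phi_B*|f_\omega|^2 .
\]
For small $\delta$, let $Y_H$ be the set of $z$ with $m_H(z)\ge\delta F_H(z)$ and $\fint_{z+B}v\ge\delta$. We claim that
\begin{multline}\label{E:plank}
\fint_{z+B}P_H^p\,v\lesssim\delta^cF_H(z)^p\\
+M^{1-r}1_{Y_H}(z)\sum_{\omega\subset\Omega_0}\nu(\omega)\int_{\{|\tilde f_\omega|\le F_H(z)/\delta\}}\phi_B(z-y)|\tilde f_\omega(y)|^p\,dy .
\end{multline}
Normalize $z=0$ and $F_H(0)=1$, and use the measure $dy/|B|$. For $\Theta\ge1$, split $\psi_Bf_\omega$ into its parts on $\{|\tilde f_\omega|\le\Theta\}$ and on the complement. Apply to both parts a smooth Fourier cutoff, adapted to a fixed dilate of $\Pi_\omega$, that reproduces $\psi_Bf_\omega$. Summing over $\omega$ gives $\psi_Bf_{j,H}=f_j^\flat+f_j^\sharp$. Fix $\bar p\in(p,p_{n-1})$. By Plancherel's theorem and Lemma \ref{L:slab},
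\[
\|f_j^\sharp\|_2\lesssim\Theta^{1-r},\qquad\|f_j^\flat\|_{\bar p}\lesssim\Theta^{1-p/\bar p}.
\]
Apply Lemma \ref{L:MR} to the $f_j^\sharp$. With $q=2(k+1)\theta_k>2$, the set $\{P_H>t\}\cap B$ has measure
\[
\lesssim t^{-\bar p}\Theta^{\bar p-p}+(\Theta^{1-r}/t)^q .
\]
For $t\ge1$ take $\Theta=t^{1-c}$. This shows that $\|P_H\|_{L^{p+c}(B)}\lesssim1$. Also $\|P_H\|_{L^2(B)}\lesssim m_H$. So H\"older's inequality proves \eqref{E:plank} when $0\notin Y_H$.

When $0\in Y_H$, take $\Theta=1/\delta$. The set where $|f^\sharp_0|>\delta^c$ has measure $O(\delta^c)$, so it contributes $O(\delta^{c})$. Elsewhere $P_H\lesssim|f_0^\flat|+\delta^c$. Finally, Lemma \ref{L:slab}, H\"older's inequality in $\omega$, and $\nu_0(N(H))\lesssim1/M$ bound $\|f_0^\flat\|_p^p$ by the last term of \eqref{E:plank}.

\emph{Step 5: summation.} Let $\delta$ be a large power of $1/M$, and let $\mu$ be the average of $\phi_{B(H,w)}$ over the heavy flats. Integrate \eqref{E:plank} in $z$ and sum over heavy $H$. The first term contributes $O(1/M)$. So do the parts of the second term where $y\notin z+\delta^{-1}B$ or $|\tilde f_\omega(y)|\le\delta F_\mu(y)$.

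In the remaining part put $F=\max(F_\mu(y),|\tilde f_\omega(y)|)$. Then $m_H(z)\ge\delta^3F$. By (U1), at the point $y$,
\[
G_j(N(H))\ge\delta^CF\quad\text{for all }j,\qquad\mu*v\ge\delta^C .
\]
Fix $(\omega,y)$. By \eqref{E:alt} and (b), either only $O(1)$ flats $H$ occur, or $|\tilde f_\omega(y)|^p\le\delta^{-C}\cB_\mu(y)^p\,\mu*v(y)$. Therefore
\[
\sum_{H\text{ heavy}}\int P_H^p\,v\lesssim M^{-1}+M^{1-r}+M^C\cM_{k+1}^p .
\]
With \eqref{E:point}, this proves \eqref{E:goal}.
\end{proof}

\subsection{Exponents near two}\label{S:small}
Let $2<p<2+2/n$, and choose $\theta_n$ with $2(n+1)\theta_n>p$. Let $B=B(\R^n,1)$. The mean of $v$ on any translate of $B$ is $O(\rho)$. By H\"older's inequality, Lemma \ref{L:MR} and (U2),
\[
\fint_{z+B}\min_j|f_j|^p\,v\lesssim\rho^c\max_j\Big(\sum_\theta\phi_B*|f_{j,\theta}|^2(z)\Big)^r .
\]
Integrating in $z$ gives $\cM_n\lesssim\rho^c/\cD$. By Proposition \ref{P:red}, $\cM_0\lesssim(\rho^c/\cD)^c$. For $\rho=1$ we have $\cM_0=1$, so $\cD\lesssim1$ uniformly in $R$. For general $\rho$ we then obtain Proposition \ref{P:Dec} for this $p$.

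\subsection{The full range}
By interpolation with Section \ref{S:small}, it suffices to treat $v=1$. Let $q\ge2+2/n$ be the supremum of the exponents for which $\cD$ is bounded in $R$. Suppose for contradiction that $q<p_n$. Fix $\bar p\in(q,p_n)$. Choose $\theta_n$ and $\sigma<1$ so that $\kappa\ge2^{-\sigma}$ in Lemma \ref{L:infl} for all $p$ slightly above $q$. This is possible precisely because $q<p_n$.

We choose, in this order: a large integer $N$, a small $\eps$, an exponent $p>q$ close to $q$, a large $M$, and a large $R$. Exponents $c,C$ are independent of all five. Implicit constants are independent of $M$ and $R$. Since $\cD\to\infty$ with $R$, the number $\lambda=1/\cD$ is smaller than every power of $M$ that occurs below.

\emph{Step 1: an extremal function with controlled scales.} By Proposition \ref{P:red}, $\cM_n\gtrsim1$. Lemma \ref{L:reg}, with $\eta$ a small constant, then gives $M$-regular $f_0,\dots,f_n$ on transversal $W$-cubes with $\|\min|f_j|\|_p\gtrsim1$. Let $w<W$ be the largest of their scales, say that of $f_0$. Put $w_*=\max(1,W(w/W)^8)$.

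Removing heavy slabs successively, write $f_0=f+f'$. Here $f$ is covered by $M^{C_2}$ $w_*$-slabs, and $f'$ has mass at most $M^{-C_2}$ in each $w_*$-slab. By \eqref{E:star}, three applications of Lemma \ref{L:infl}, and \eqref{E:Asmall},
\[
\big\|\min(|f'|,|f_1|,\dots,|f_n|)\big\|_p\lesssim M^{-1}+M^{C-cC_2}.
\]
Fix $C_2$ so that this is $O(1/M)$. Then $\|f\|_p\gtrsim1$. Also $w_*>1$, for otherwise $\|f\|_p\lesssim M^{C_2}\lambda$.

From now on $\nu$ is the measure of $f$. Its mass is $\sim1$, which forces $W/w\gtrsim M$. Put $\ell=\lfloor N^{-1}\log_2(W/w)\rfloor$ and $w_k=2^{-k\ell}W$ for $0\le k\le8N$. Every $w_N$-slab has mass $O(1/M)$, and $f$ is covered by $M^{C_2}$ slabs at each scale $w_k$. Interpolate Lemma \ref{L:slab} at $\bar p$ with lossless decoupling just below $q$. As $p$ is close to $q$,
\begin{equation}\label{E:free}
\text{cubes covered by $O(M^{C_2})$ slabs decouple in $L^p$ with constant $O(M^\eps)$.}
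\end{equation}

\emph{Step 2: uniformization.} In each $w_k$-cube $\Omega$, label the $w_{k+1}$-cubes of positive mass as follows. For $x=0,\eps,2\eps,\dots$ in turn, as long as the unlabelled cubes of some slab have mass greater than $M^{-x-\eps}\nu(\Omega)$, give them the label $x$. Once $x\ge C_2$, give the label $x$ to all that remain. The cubes labelled $x$ are covered by $M^{x+\eps}$ slabs. Their mass in any slab is at most $M^{-x}\nu(\Omega)$.

The number of label sequences does not depend on $M$. So there is one sequence $x_0,\dots,x_{8N-1}$ for which the corresponding part $g$ of $f$ has $\|g\|_p\gtrsim1$. Write $x(a,b)=\sum_{a\le k<b}x_k$ and $\tilde g_\Omega=\nu(\Omega)^{-1/2}g_\Omega$. For a $w_a$-cube $\Omega$ and $b>a$,
\begin{equation}\label{E:spread}
\text{$\tilde g_\Omega$ is admissible, with mass at most $M^{-x(a,b)}$ in each $w_b$-slab.}
\end{equation}
In particular $x(0,8N)\le C_2+1$.

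By Lemma \ref{L:slab}, applied level by level, the $w_b$-cubes of $g_\Omega$ decouple in $L^{\bar p}$ with constant $O(M^{x(a,b)+8N\eps})$. Interpolation with Section \ref{S:small} gives \eqref{E:slab} at the exponent $p$, with this constant as $Y$. Hence
\begin{equation}\label{E:star2}
|\tilde g_\Omega|\le M^{C(x(a,b)+N\eps)}S_{w_b}\tilde g_\Omega+e,\qquad\|e\|_p\lesssim M^{-N\eps}.
\end{equation}

\emph{Step 3: the labels cannot drop quickly.} Let $a<b$ and $b'=2b-a\le8N$. By \eqref{E:free}, some $w_a$-cube $\Omega$ has $\|\tilde g_\Omega\|_p\gtrsim M^{-\eps}$. Let
\[
B=\{|x-2t\xi_\Omega|\le1/w_{b'},\ |t|\le w_b^{-2}\},\qquad A_\omega=(\phi_B^+*|\tilde g_\omega|^p)^{1/p},
\]
where $\omega$ ranges over the $w_b$-cubes in $\Omega$. Choose $\omega$ with probability $\nu(\omega)/\nu(\Omega)$. The local form of \eqref{E:free} gives
\begin{equation}\label{E:lower}
\big\|(\E A_\omega^2)^{1/2}\big\|_p\gtrsim M^{-2\eps}.
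\end{equation}
Since $w_aw_{b'}=w_b^2$, (U1) shows that $(S_{w_{b'}}\tilde g_\omega)^2$ is dominated by its slowly varying average against $\phi_B$. So \eqref{E:star2} gives
\begin{equation}\label{E:upper}
A_\omega\lesssim M^{C(x(b,b')+N\eps)}\big(\phi_B*(S_{w_{b'}}\tilde g_\omega)^2\big)^{1/2}+e_\omega,\qquad\|e_\omega\|_p\lesssim M^{-N\eps}.
\end{equation}
Combining the two bounds, $\|S_{w_{b'}}\tilde g_\Omega\|_p\gtrsim M^{-C(x(b,b')+N\eps)}$. By Lemma \ref{L:avg} and \eqref{E:spread},
\begin{equation}\label{E:nogap}
x(a,b)\le C\big(x(b,2b-a)+N\eps\big).
\end{equation}
When $a=0$ and $b\ge N$, the left side may be replaced by $1$, because $w_N$-slabs have mass $O(1/M)$. Hence $x(N,2N)\ge c$ and $x(4N,8N)\ge c$.

So some $k<2N$ has $x_k\ge c/N$. By \eqref{E:nogap} with $b=a+1$, and since $\eps$ is small in terms of $N$, we get $x_k\ge c(N)>0$ for all $2N\le k<4N$. By pigeonholing, fix such a $k$ with $x_{k+1}\le C/N$.

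\emph{Step 4: the contradiction.} Take $a=k$ and $b=k+1$ in Step 3, and let $\omega_0,\dots,\omega_n$ be independent copies of $\omega$. The function $F=(\E A_\omega^p)^{1/p}$ has $\|F\|_p\lesssim1$. So the lower bound \eqref{E:lower} comes from the set where $(\E A_\omega^2)^{1/2}\ge M^{-3\eps}F$. Using \eqref{E:PZ} there,
\[
\E\big\|\min_jA_{\omega_j}\big\|_p^p\gtrsim M^{-C\eps}.
\]
In a tuple that is not transversal, one cube is within $O(w_{k+1})$ of a hyperplane through the centers of the others. Such tuples of cubes carrying $g$ have probability $O(M^{-x_k})$, which is negligible. So some transversal tuple has $\|\min_jA_{\omega_j}\|_p\gtrsim M^{-C\eps}$. For the functions $\tilde g_{\omega_j}$, \eqref{E:upper} gives
\[
\cA(w_{k+2})\gtrsim M^{-C(x_{k+1}+N\eps)}\ge M^{-C/N}.
\]
On the other hand, apply Lemma \ref{L:infl} $J=\lceil\log_28N\rceil$ times, with $w_{k+1}$ as the side of the transversal cubes. Each application doubles the number of levels, until we reach $w_{8N}$. By \eqref{E:Asmall}, \eqref{E:spread} and $x(4N,8N)\ge c$,
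\[
\cA(w_{k+2})\lesssim\cA(w_{8N})^{\kappa^J}\lesssim M^{-cN^{-\sigma}}.
\]
Since $\sigma<1$, these two bounds are incompatible for large $N$ and $M$. Thus $q\ge p_n$, and Proposition \ref{P:Dec} is proved. \qed

\section{Some examples}\label{S:B}
\emph{The exponent.} If $\widehat f=1_{\{|\xi|\le W\}}$, then $|e^{it\Delta}f|\gtrsim W^{d/2}\|f\|_2$ for $|x|\le c/W$ and $|t|\le cW^{-2}$. So \eqref{E:Str} fails in $L^q$ for every $q>2+4/d$.

\emph{The Euclidean factor.} The following example is Bourgain's \cite{Bo}. On the square torus take $\widehat f=1_{[1,W]^d}$. Let $q\le W^{1/10}$ be odd and $(a,q)=1$. By Gauss sums, $|e^{it\Delta}f|\gtrsim W^dq^{-d/2}$ on boxes of volume $\sim W^{-d-2}$ around the points $2\pi(b/q,a/q)$, $b\in\mathbb Z^d$. Summing over $a,b,q$ gives $\|e^{it\Delta}f\|_p^p\gtrsim\log W\,\|f\|_2^p$ for $p=2+4/d$. So $m\ge1$ is necessary.

\emph{The direction of separation.} As in \cite{DDFZ}, take a band-limited function of the Euclidean variables and its modulation by a periodic frequency of size $W$. The two waves have the same modulus, so the $L^s$ norm of their product does not decay in $W$. Thus Theorem \ref{T:Bil} fails for separation in a periodic direction alone.

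\begin{thebibliography}{99}
\bibitem{Ba} A. Barron, On global-in-time Strichartz estimates for the semiperiodic Schr\"odinger equation, Anal. PDE 14 (2021).
\bibitem{BCP} A. Barron, M. Christ, B. Pausader, Global endpoint Strichartz estimates for Schr\"odinger equations on the cylinder $\R\times\T$, Nonlinear Anal. 206 (2021).
\bibitem{BV} P. B\'egout, A. Vargas, Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation, Trans. Amer. Math. Soc. 359 (2007).
\bibitem{BCT} J. Bennett, A. Carbery, T. Tao, On the multilinear restriction and Kakeya conjectures, Acta Math. 196 (2006).
\bibitem{Bo} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, Geom. Funct. Anal. 3 (1993).
\bibitem{BD} J. Bourgain, C. Demeter, The proof of the $\ell^2$ decoupling conjecture, Ann. of Math. 182 (2015).
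\bibitem{BD2} J. Bourgain, C. Demeter, A study guide for the $\ell^2$ decoupling theorem, Chinese Ann. Math. Ser. B 38 (2017).
\bibitem{BG} J. Bourgain, L. Guth, Bounds on oscillatory integral operators based on multilinear estimates, Geom. Funct. Anal. 21 (2011).
\bibitem{CDW} A. Cushman, C. Demeter, S. Wu, Near optimal three-fold additive energy bound for points on convex curves, arXiv:2608.12316.
\bibitem{DP} G. De Philippis, A. Pigati, Michael--Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds, arXiv:2601.10647.
\bibitem{DDFZ} Y. Deng, B. Di, C. Fan, Z. Zhao, Bilinear estimate for Schr\"odinger equation on $\R\times\T$, arXiv preprint, July 2024.
\bibitem{DDMYY} Y. Deng, B. Di, J. Ma, D. Yan, K. Yang, Long-time Strichartz estimates on 3D waveguide with applications, arXiv:2601.20392.
\bibitem{DFGGL} Y. Deng, C. Fan, S. Guo, Z. Guo, Y. Luo, Sharp Strichartz estimates on the one-dimensional torus, arXiv:2609.18670.
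\bibitem{DFYZZ} Y. Deng, C. Fan, K. Yang, Z. Zhao, J. Zheng, On bilinear Strichartz estimates on waveguides with applications, J. Funct. Anal. 287 (2024).
\bibitem{D1} B. Dodson, Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation when $d\ge3$, J. Amer. Math. Soc. 25 (2012).
\bibitem{D2} B. Dodson, Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=2$, Duke Math. J. 165 (2016).
\bibitem{D3} B. Dodson, Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state, Adv. Math. 285 (2015).
\bibitem{DGL} X. Du, L. Guth, X. Li, A sharp Schr\"odinger maximal estimate in $\R^2$, Ann. of Math. 186 (2017).
\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame, R. Sentis, Regularity of the moments of the solution of a transport equation, J. Funct. Anal. 76 (1988).
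\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou, H. Wang, On Falconer's distance set problem in the plane, Invent. Math. 219 (2020).
\bibitem{GMW} L. Guth, D. Maldague, H. Wang, Improved decoupling for the parabola, J. Eur. Math. Soc. 26 (2024).
\bibitem{HK} S. Herr, B. Kwak, Global well-posedness of the cubic nonlinear Schr\"odinger equation on $\T^2$, Invent. Math. (2026), arXiv:2502.17073.
\bibitem{IP} A. Ionescu, B. Pausader, The energy-critical defocusing NLS on $\T^3$, Duke Math. J. 161 (2012).
\bibitem{KT} M. Keel, T. Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998).
\bibitem{Par} Parabola decoupling inequalities with constant loss, preprint, arXiv:2612.14426.
\bibitem{TT} H. Takaoka, N. Tzvetkov, On 2D nonlinear Schr\"odinger equations with data on $\R\times\T$, J. Funct. Anal. 182 (2001).
\bibitem{Tao} T. Tao, A sharp bilinear restriction estimate for paraboloids, Geom. Funct. Anal. 13 (2003).
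\bibitem{TVV} T. Tao, A. Vargas, L. Vega, A bilinear approach to the restriction and Kakeya conjectures, J. Amer. Math. Soc. 11 (1998).
\bibitem{TVZ} T. Tao, M. Visan, X. Zhang, The nonlinear Schr\"odinger equation with combined power-type nonlinearities, Comm. Partial Differential Equations 32 (2007).
\end{thebibliography}
\end{document}
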